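# Er₂Ti₂O₇: Proof of Quantum Order by Disorder in the Large-Spin XY Pyrochlore Antiferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** The noncoplanar $\psi_2$ order of Er$_2$Ti$_2$O$_7$ has been attributed to zero point fluctuations, mainly on the evidence of harmonic spin wave theory. We prove that these fluctuations produce long range order in the full quantum model at large spin. For the exchange ratios measured in the material and every sufficiently large $S$, the infinite lattice has six $\psi_2$ ground states, and the order survives to temperatures of order $JS/(\ln S)^{100}$. The proof combines an analytic bound on the zero point energy with a quantum Peierls argument that needs no reflection positivity. It does not reach $S=1/2$.

---

Frustrated interactions often leave a family of classical ground states that no symmetry relates, so that the choice among them falls to fluctuations. This is order by disorder [1]. It involves two claims: that certain members of the family have the lowest fluctuation energy, and that this small bias makes an infinite system order. Spin wave theory addresses only the first. The second is delicate, because the bias that opposes domain walls comes from the same fluctuations that could create them.

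The best known candidate is Er$_2$Ti$_2$O$_7$. Champion *et al.* [2] identified its $\psi_2$ structure and argued, from a classical calculation of soft modes, that zero point motion stabilizes it. Numerical evaluations of the harmonic zero point energy followed, for their model [3], for the anisotropic exchange of the material [4,5], and for general couplings [6]. Perturbation theory [7] and high temperature series [8] point to the same state. To our knowledge, however, long range order has not been proved for the quantum model. Rigorous proofs of selection by spin waves use reflection positivity [9], which is not known to hold here, and their quantum version [10] needs $T\gg JS^{3/2}$, far above the magnon energies. A recent quantum Peierls argument [11] treats perturbations of classical models whose walls already cost energy. In this Letter we prove both claims at large spin, down to $T=0$.

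We take spins of length $S$ with the general nearest neighbor exchange, in the local $\langle111\rangle$ frames of Ref. [5]:

$$
\begin{aligned}
H=\sum_{\langle ij\rangle}\Big\{&J_{zz}S_i^zS_j^z-J_\pm(S_i^+S_j^-+{\rm h.c.})+J_{\pm\pm}(e^{i\phi_{ij}}S_i^+S_j^++{\rm h.c.})\\
&-J_{z\pm}\big[S_i^z(e^{-i\phi_{ij}}S_j^++{\rm h.c.})+i\leftrightarrow j\big]\Big\}.
\end{aligned}\tag{1}
$$

The cell $x\in\mathbb Z^3$ contains the sites $(x,j)$, $j=0,\dots,3$. We assign to it the tetrahedra $\{(x,j)\}_j$ and $\{(x-e_j,j)\}_j$, where $e_0=0$ and $e_{1,2,3}$ are the unit vectors. A bond between sublattices $0$ and $a$, or between the other two, has phase $\phi_a=2\pi(a-1)/3$. We set $2J_\pm=1$ and define

$$\eta=J_{\pm\pm}/J_\pm,\qquad \Delta=-J_{zz}/2J_\pm,\qquad \kappa=J_{z\pm}/J_\pm .$$

Up to a constant, $H$ is a sum of tetrahedron terms $h_\triangle$, each consisting of six bonds plus $\frac32\sum_{i\in\triangle}\mathbf S_i^2$. Let $\chi_0(j)=1$, and let $\chi_a(j)$ be $+1$ for $j\in\{0,a\}$ and $-1$ otherwise. With $\mathbf m_a=\frac12\sum_j\chi_a(j)\mathbf S_j$,

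$$
2h_\triangle=3(1-\Delta)(m_0^z)^2+\sum_{a=1}^3\Big[(4+2\eta)(m_a^\parallel)^2+(4-2\eta)(m_a^\perp)^2+(3+\Delta)(m_a^z)^2-2\kappa\{m_a^\parallel,m_a^z\}\Big],\tag{2}
$$

where $\parallel$ and $\perp$ are the in-plane directions along and across the angle $\phi_a$. We work in the $\Gamma_5$ phase [6,12],

$$|\eta|<2,\qquad \Delta<1,\qquad 2\kappa^2<(2+\eta)(3+\Delta).\tag{3}$$

Here $h_\triangle$ is a sum of squares. Classically it vanishes only when all four spins point along one direction $\mathbf n(\theta)=(\cos\theta,\sin\theta,0)$. The $\psi_2$ states have $\theta=q\pi/3$, and the coplanar $\psi_3$ states lie midway between them.

Let $S\varepsilon(\theta)$ be the harmonic zero point energy per cell. Two symmetries are available: time reversal, and a cyclic permutation of $e_{1,2,3}$ and of the sublattices, combined with a spin rotation by $2\pi/3$. They give $\varepsilon$ the period $\pi/3$. A transposition combined with a spin reflection shows that $\varepsilon$ is even. Put $\theta_0=0$ for $\eta>0$ and $\theta_0=\pi/6$ for $\eta<0$, and write $\varepsilon_0=\varepsilon(\theta_0)$ and $\mathbf n_q=\mathbf n(\theta_0+q\pi/3)$. We prove two results.

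**(I)** *If*

$$0<|\eta|\le\tfrac23,\qquad 0\le\Delta\le\tfrac15,\qquad \kappa^2\le|\eta|/32,\tag{4}$$

*then, for some $c>0$,*

$$\varepsilon(\theta)\ge\varepsilon_0+c\,[1-\cos6(\theta-\theta_0)].\tag{5}$$

**(II)** *Suppose that (3) and (5) hold. There are constants $S_0$ and $C$ such that, for $S\ge S_0$ and $0\le T\le S/(\ln S)^{100}$, the infinite lattice has six translation invariant equilibrium states, $q=0,\dots,5$, with*

$$\langle\mathbf n_q\cdot\mathbf S_i\rangle_q\ge S\,[1-C(\ln S)^{-12}]\quad\text{at every site}.\tag{6}$$

Equilibrium states are KMS states for $T>0$ and ground states for $T=0$. The couplings of Er$_2$Ti$_2$O$_7$ satisfy (4), as we check at the end. The two proofs are independent, and some letters are reused between them.

To prove (I), we isolate the term of order $\eta^3$, known from perturbation theory to be the leading one [7], and bound all the others. Let $\nabla$ map a function on sites to its components $m_{1,2,3}$ on every tetrahedron, and let $\Phi$ multiply component $a$ by $\phi_a$. By (2), the in-plane, out-of-plane and mixed blocks of the Hessian are

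$$B=\nabla^\dagger[4-2\eta\cos2(\theta-\Phi)]\nabla,\qquad A=6(1-\Delta)+4\Delta\nabla^\dagger\nabla,\qquad G=2\kappa\nabla^\dagger\mathsf s\nabla,\tag{7}$$

with $\mathsf s=\sin(\theta-\Phi)$. We use $\int_0^\infty\ln(1+\omega^2/\nu^2)\,d\nu=\pi\omega$. The product of $\omega^2+\nu^2$ over the modes is $\det A\,\det[B-(G+\nu)A^{-1}(G-\nu)]$. Hence, up to a constant,

$$
\begin{aligned}
\varepsilon(\theta)&=\frac1{2\pi}\int_0^\infty d\nu\,\big\langle\ln\det(1-V)\big\rangle_k,\\
V&=\tfrac\eta2Y^\dagger\cos2(\theta-\Phi)Y+\kappa^2Y^\dagger\mathsf s\nabla A^{-1}\nabla^\dagger\mathsf sY-\tfrac{\nu\kappa}2[Y^\dagger\mathsf sY,A^{-1}],
\end{aligned}\tag{8}
$$

where $Y=2\nabla(4\nabla^\dagger\nabla+\nu^2A^{-1})^{-1/2}$ and $\langle\cdot\rangle_k$ is the zone average.

In reciprocal space $\nabla\nabla^\dagger=1+X$, where the $6\times6$ matrix $X$ has off-diagonal blocks $F$ and $F^\dagger$. Their entries are $F_{ab}=f_{a\oplus b}$, with $f_a=\frac14\sum_j\chi_a(j)e^{ik\cdot e_j}$ and $\chi_{a\oplus b}=\chi_a\chi_b$. Put $f=|f_0|$, so that $\langle f^2\rangle_k=\frac14$, and $w=(f_1,f_2,f_3)^T$. Including the index $0$ extends $F$ to a unitary matrix, which gives $FF^\dagger=1-ww^\dagger$ and $F\bar w=-\bar f_0w$.

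Thus $X$ has eigenvalues $\pm1$, twice each, and $\pm f$. Let $\Pi$ project on the last two eigenvectors, which span $(w,0)$ and $(0,\bar w)$, and put $\Sigma=X\Pi/f$. For $U=e^{i\Phi}$ we have $U^3=1$ and $\Pi U\Pi=\mu\Pi$, with $|\mu|\le1$.

At $\eta=\kappa=0$ the squared frequencies are $\omega_0^2=48+16\Delta$, twice, and $\omega_0^2s_\pm$, where

$$s_\pm=\tfrac12(1\pm f)\big[1-\tfrac\delta2(1\mp f)\big],\qquad \delta=\frac{4\Delta}{3+\Delta}\le\tfrac14 .$$

Put $y=\nu^2/\omega_0^2$ and $p=1/(1+y)$. The nonzero eigenvalues of $YY^\dagger$ are $p$, $p$ and $s_\pm/(s_\pm+y)\le p$. With $\varpi=(1-f^2)/4$ and $d=(s_++y)(s_-+y)$, this means that

$$
\begin{gathered}
2YY^\dagger/p=1+X+R,\qquad R=\sigma_1\Pi-\sigma_2\Sigma,\\
\sigma_1=\frac{s_+s_-(1+2y)-2\delta\varpi y^2}{d},\qquad
\sigma_2=f\,\frac{s_+s_--2\delta\varpi y}{d}=f\Big[1-\frac{y(1+y)}d\Big].
\end{gathered}\tag{9}
$$

Let $\varrho=1/(1+2y)\le p$. Since $3\varpi/4\le s_+s_-\le\varpi$ and $y^2\le d\le1/4\varrho^2$,

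$$|\sigma_1|\le1,\qquad \sigma_1\ge(1-f^2)\big(\tfrac34\varrho-\tfrac18\big),\qquad -f/48\le\sigma_2\le\varrho^2f.\tag{10}$$

Only the harmonics $\cos6j\theta$ survive the zone average in (8). The angle dependent term of order $\eta^3\kappa^0$ in the integrand is

$$-\tfrac23(\eta/4)^3p^3I\cos6\theta,\qquad 8I={\rm Re}\,\big\langle{\rm Tr}[(1+X+R)U]^3\big\rangle_k .$$

We expand this trace in $R$. The part without $R$ is $6+6(4f^2-1)$, with average $6$. The part linear in $R$ is

$$3\sigma_1\big[2+{\rm Tr}(\Pi UXUXU)\big]-3\sigma_2{\rm Tr}\,[\Sigma(3X_0-X)],$$

where $X_0$ is $X$ with $F$ replaced by $f_0$ times the identity. The second trace lies in $[-8f,4f]$, and the first bracket has nonnegative real part.

Moreover, $(1-f^2){\rm Tr}(\Pi UXUXU)$ averages to zero. It is a sum of terms $e^{i(\phi_a+\phi_b+\phi_c)}\bar f_af_{a\oplus b}\bar f_{b\oplus c}f_c$ and of the same terms with each $f$ conjugated. The product of four $f$'s averages to $\delta_{ac}/16-1/64$, which is independent of $b$, and $\sum_be^{i\phi_b}=0$. By (10), the $\sigma_1$ term therefore contributes at least $\frac92(\frac34\varrho-\frac18)$.

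Because $RUR=\mu R^2$, the remaining parts are

$$6|\mu|^2(\sigma_1^2+\sigma_2^2)-6\mu\sigma_1\sigma_2{\rm Tr}(\Sigma UXU)+\mu^3(2\sigma_1^3+6\sigma_1\sigma_2^2).$$

Their real part is at least $4|\mu\sigma_1|^2-12|\mu\sigma_1\sigma_2|\ge-9\sigma_2^2$. Negative values of $\sigma_2$ cost less than $0.126$ in total, so

$$8I\ge6+\tfrac92\big(\tfrac34\varrho-\tfrac18\big)-3\varrho^2-\tfrac94\varrho^4-0.126\ge5.31-\tfrac{15}8p^2.\tag{11}$$

With the weight $p^3d\nu$, the mean of $p^2$ is $35/48$. The mean of $I$ thus exceeds $0.49$.

To bound the remainder, write $V=\sum_{|m|\le2}e^{im\theta}V_m$. We have $\|\nabla A^{-1}\nabla^\dagger\|\le\frac13$, and the spectrum of $A^{-1}$ has width at most $5/96$. In every Schatten norm, the ratios of $\|V_{\pm2}\|$, $\|V_{\pm1}\|$ and $\|V_0\|$ to $\|YY^\dagger\|$ are therefore at most $v_2$, $v_1\sqrt y$ and $v_0$, where

$$v_2=|\eta|/4+\kappa^2/12,\qquad v_1=|\kappa|/10,\qquad v_0=\kappa^2/6 .$$

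The logarithmic series converges. By Hölder's inequality, the trace of a product of $n$ factors, $2l$ of them $V_{\pm1}$, is at most the product of the $v$'s times $y^l{\rm Tr}(YY^\dagger)^n$. Rescaling $\nu$ in each band and using $s_++s_-\le1$, we bound the integral of the latter by $(2+\sqrt2)\int y^lp^nd\nu$.

A product that contributes to $\cos6j\theta$ with $j\ge1$ has $n-l\ge3$, so $y^lp^n\le p^3$. If it is independent of $\kappa$ and is not the cubic term, then $n\ge5$, and we gain the factor $35/48$.

It remains to count the products. Multiply the coefficient of $e^{6ij\theta}$ in $-\ln(1-v_0-2v_1\cos\theta-2v_2\cos2\theta)$ by $j^2$, and sum over $j\ge1$. Factorizing the argument of the logarithm gives

$$\Psi=\frac16\sum_z\frac1{(z^2-4)(z^2-1)^2},\tag{12}$$

where $z$ runs over the two roots of $v_2(z^2-2)+v_1z+v_0=1$. Relative to the cubic term $(|\eta|/4)^3/3$, every contribution is largest at $|\eta|=2/3$ and $\kappa^2=|\eta|/32$.

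For $|\eta|=2/3$ and $\kappa=0$ we have $z^2=8$, and the ratio of $\Psi$ to the cubic term is $54/49$. For $\kappa^2=1/48$ we have $z^2\approx7.680$ and $8.162$, and the ratio is below $1.164$. In the units in which the leading term exceeds $0.49$, the remainder is thus at most

$$(2+\sqrt2)\big[\tfrac{35}{48}\cdot\tfrac5{49}+1.164-\tfrac{54}{49}\big]<0.47 .$$

Since $1-\cos jx\le j^2(1-\cos x)$, this proves (I).

We now turn to (II). A wall between two selected domains has width of order $S^{1/2}$ and tension of order $S^{3/2}$, whereas destroying the zero point correlations costs only $O(S)$ per site. The system can therefore be cut along a well ordered surface for much less than the price of a wall. This observation replaces reflection positivity in a contour argument of Pirogov–Sinai type [13], coarse grained as for classical continuous spins [14].

Put $\lambda=\lceil\ln S\rceil$ and $\alpha=\lambda^{-99}$. We partition $\mathbb Z^3$ into nested cubes of three sizes:

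- *boxes*, of side $r=\lambda^{100}$;
- *tiles*, of side $\ell_0$, the multiple of $r$ nearest to $\sqrt S$;
- *blocks*, of side $\ell=M\ell_0$, with $M=\lambda^{24}$.

Distances are in the maximum norm, and $|V|$ counts cells. The positive constants $C$ and $c$ depend only on the couplings, and $S$ is large. We take $T>0$ until the last step. The entropy $\mathcal S$ contributes at most $C\alpha S$ per cell to any free energy.

Let $h_x\ge0$ be the sum of the two tetrahedron terms of cell $x$. For a finite set $V$ and an in-plane unit vector $\mathbf n$, replace every spin outside $V$ by the classical vector $S\mathbf n$. The free energy $F^{\mathbf n}(V)$ is the minimum of

$$\mathcal F(\sigma)=\sum_x\sigma(h_x)-T\mathcal S(\sigma)$$

over states $\sigma$ on $V$. We write $F^q$ when $\mathbf n=\mathbf n_q$. It is additive over sets that share no tetrahedron. Filling extra cells with coherent states gives

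$$F^{\mathbf n}(V')\le F^{\mathbf n}(V)+CS|V'\setminus V|\qquad(V\subset V').\tag{13}$$

Measuring all spins in the coherent state basis yields random unit vectors $\Omega_i$, with expectation $\mathbb E$. Outside $V$ we set $\Omega_i=\mathbf n$. The variable $(S+1)\Omega_i$ reproduces $\mathbf S_i$ in any expression linear in that spin [15]. Hence, for a unit vector $\mathbf v$ and $i\in V$, and for $i,j\in\triangle$ respectively,

$$\mathbb E|\Omega_i-\mathbf v|^2=2\,\frac{1+\sigma(S-\mathbf v\cdot\mathbf S_i)}{S+1},\qquad
\mathbb E\big[|\Omega_i-\Omega_j|^2+(\Omega_i^z)^2\big]\le C\,\frac{\sigma(h_\triangle)+S}{S^2}.\tag{14}$$

We need five estimates. The first is that spin wave theory is accurate on a box $Q$, as in rigorous work on the ferromagnet [16]. With $u(\Omega)=\min_q|\Omega-\mathbf n_q|^2$,

$$\sum_{x\in Q}\sigma(h_x)\ge S|Q|\big[\varepsilon_0-\alpha+c\,{\rm avg}_Q\,\mathbb Eu(\Omega_i)\big]\qquad(Q\subset V),\tag{15}$$

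$$F^q(V\cup Q)\le F^q(V)+S|Q|(\varepsilon_0+\alpha)\qquad(Q\cap V=\emptyset).\tag{16}$$

To prove (15), fix a site $o\in Q$, and let $H'$ be the sum of $h_\triangle$ over the tetrahedra inside $Q$ that avoid $o$. For any $\theta$ we can write $H'=\sum_mL_m^2$, where the $L_m$ are local real linear forms in $\mathbf S_i-S\mathbf n(\theta)$. Split each into parts $L_m^\perp$ and $L_m^\parallel$, transverse and parallel to $\mathbf n(\theta)$. Put $N_i=S-\mathbf n(\theta)\cdot\mathbf S_i$ and $N=\sum_{i\ne o}N_i$. Then

$$[L_m^\perp,L_{m'}^\perp]=i\sum_j(S-N_j)K^j_{mm'},$$

with local real matrices $K^j$.

For harmonic oscillators, the ground state energy of a sum of squares is half the trace norm of the commutator matrix (compare Ref. [17]). Cutting a large torus into boxes changes this norm by $O(r^2)$ per box, so $\|\sum_jK^j\|_1=2\varepsilon(\theta)|Q|+O(r^2)$. The trace of a positive matrix bounds the trace norm of its imaginary part. Applied to $\sigma(L_m^\perp L_{m'}^\perp)$, this gives

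$$\sum_m(L_m^\perp)^2\ge S\varepsilon(\theta)|Q|-CSr^2-CN .$$

We also have $L_m^2\ge(1-S^{-1/8})(L_m^\perp)^2-S^{1/8}(L_m^\parallel)^2$ and $\sum_m(L_m^\parallel)^2\le CN^2$. Therefore

$$H'+CS^{7/8}N\ge S\varepsilon(\theta)|Q|-CSr^2\tag{17}$$

on the subspace $N\le2S^{3/4}$. On the subspace $N\ge S^{3/4}$ the inequality is trivial. We join the two with smooth functions $K_{1,2}(N)$ obeying $K_1^2+K_2^2=1$, using

$$\sum_mK_mH'K_m=H'-\tfrac12\sum_m[K_m,[K_m,H']].\tag{18}$$

Each term of $H'$ has norm $O(S^2)$ and changes $N$ by at most $2$. The error is thus $O(r^3S^{1/2})$, and (17) holds on the whole space.

Apply (17) to the state conditioned on $\Omega_o$, with $\theta$ the azimuth of $\Omega_o$. If $\mathcal E$ is the left side of (15), summing (14) along paths gives

$$\sum_{i\in Q}\mathbb E|\Omega_i-\mathbf n(\theta)|^2\le Cr^4(\mathcal E+Sr^3)/S^2 .$$

The term in $N$, and the replacement of $u(\mathbf n(\theta))$ by the average of $u(\Omega_i)$, then cost at most $Cr^4S^{-1/8}(\mathcal E+Sr^3)$. With (5) this proves (15).

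For (16), put coherent states in the outer two layers of $Q$. Inside, use the harmonic Holstein–Primakoff ground state, projected on the physical occupation numbers. With the boundary fixed, the harmonic form is bounded below by $c/r^2$, so the moments of the boson number are bounded by powers of $r$. On this state, each $L_m$ differs from its linearization by a vector whose norm is also bounded by a power of $r$. The added energy is therefore $S\varepsilon_0|Q|+O(Sr^2)$.

The second estimate shows that low energy forces local order. Consider a state on a union of blocks $\Lambda$, with boundary direction $\mathbf n_q$. For $x$ in the box $Q$, define the excess energy

$$\xi_x={\rm avg}_Q\,\sigma(h)/S-\varepsilon_0\mathbf 1_{x\in\Lambda}+2\alpha .$$

By (15), $\xi_x\ge\alpha+c\,{\rm avg}_Q\mathbb Eu$. Let $B$ be a cube of boxes with side $L\ge\ell_0$. Let $d_B(\Omega)$ be the root mean square of $|\Omega_i-\mathbf n_{q'}|$ on $B$, minimized over $q'$. Then

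$$\mathbb E\,d_B^2\le C\,(L/\ell_0)\,\bar\xi^{\,1/2},\qquad\bar\xi={\rm avg}_B\,\xi .\tag{19}$$

We follow Modica and Mortola [18], and may assume $\bar\xi\le1$. Let $g_{q'}\in[0,1]$ be a Lipschitz function that equals $1$ within distance $\frac14$ of $\mathbf n_{q'}$ and $0$ beyond $\frac13$. Across a bond it changes by at most

$$C|\Omega_i-\Omega_j|\,\big[u(\Omega_i)+u(\Omega_j)\big]^{1/2}+C|\Omega_i-\Omega_j|^2 .$$

By the $L^1$ Poincaré inequality, Cauchy–Schwarz and (14), the expected mean deviation of $g_{q'}$ from its average on $B$ is at most $C(L/\ell_0)\bar\xi^{1/2}$.

If ${\rm avg}_Bu\le1/32$, some $g_{q'}$ has average at least $1/12$. The fraction of sites where it vanishes is then at most $12$ times its mean deviation, and at all other sites $|\Omega_i-\mathbf n_{q'}|^2=u(\Omega_i)$. If instead ${\rm avg}_Bu>1/32$, then $d_B^2\le128\,{\rm avg}_Bu$. This proves (19).

The third estimate is the cost of a cut. Let $W$ be a set of cells and $\mathbf n$ an in-plane direction, and suppose that $\mathbf n=\mathbf n_q$ or that $W\supset\Lambda^c$. Let $\chi:\mathbb Z^3\to[0,1]$ vanish within distance $1$ of $W$, and let $\chi'_x$ be its largest change between $x$ and a cell at distance $1$. Let $Z$ be the cells of $\Lambda\setminus W$ within distance $1$ of $\{\chi<1\}$, and $Y$ the cells outside $W$ within distance $1$ of $Z$. Writing $\Omega_x$ for $\Omega_{(x,0)}$, we have

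$$
F^{\mathbf n}(\Lambda\setminus W)\le\sum_{x\notin W}\sigma(h_x)-T\mathcal S(\sigma_{\Lambda\setminus W})
+C\lambda\sum_{x\in Y}\big[S+\sigma(h_x)+S^2\chi_x'^2\,\mathbb E|\Omega_x-\mathbf n|^2\big].\tag{20}
$$

We call the last term the *cost* of the cut.

To prove (20), measure the spins in $Z$ and form $\mathbf v_i=\chi_i\Omega_i^{xy}+(1-\chi_i)\mathbf n$, where $\Omega^{xy}$ is the in-plane part. This vector must be returned to the unit circle, even in the presence of vortices. We use the averaging device of Hardt, Kinderlehrer and Lin [19]. Choose $\mathbf a$ uniformly in the disc of radius $\frac12$, and let $P(\mathbf v)$ be the point where the ray from $\mathbf a$ through $\mathbf v$ meets the unit circle. We have $|P(\mathbf v)-P(\mathbf v')|\le C\min(1,|\mathbf v-\mathbf v'|/|\mathbf v-\mathbf a|)$. The average of its square over $\mathbf a$ is at most $C\lambda(|\mathbf v-\mathbf v'|^2+1/S)$.

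Prepare each measured spin in the coherent state along $P(\mathbf v_i)$. There are three kinds of affected tetrahedra.

- One that belongs to a cell of $W$ has $\chi=0$ throughout, and costs $O(S)$.
- Any other with no unmeasured quantum spin is bounded by (14) and the inequality $|\mathbf v_i-\mathbf v_j|\le|\Omega_i-\Omega_j|+|\chi_i-\chi_j||\Omega_i-\mathbf n|$, with $i=(x,0)$.
- One that contains an unmeasured quantum spin has $\chi=1$ throughout. There $|P(\mathbf v_i)-\Omega_i|\le C|\Omega_i^z|$, so its energy is at most $C[\sigma(h_\triangle)+S]$, by (14) and the triangle inequality for the form (2).

The entropy changes by at most $C\lambda|Z|$, which completes the proof of (20).

The fourth estimate compares boundary conditions. This is necessary because the threefold symmetry moves the lattice, so the spins inside a wall cannot simply be rotated. Two blocks are *adjacent* if they touch. A finite union of blocks is *admissible* if its complement is connected. It is *ordered* if, for each $q$, its Gibbs state satisfies

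$${\rm avg}\;\mathbb E|\Omega_i-\mathbf n_q|^2\le\lambda^{-12}.$$

By (16), that Gibbs state has energy at most $S(\varepsilon_0+C\alpha)$ per cell.

Suppose that $V$ fits in a cube of blocks of side $L$, and that both $V$ and this cube are ordered. If $V$ has surface area $\mathcal A$, then

$$|F^q(V)-F^{q'}(V)|\le C\lambda^{-5}S\ell_0\,\mathcal A\qquad\text{for all }q,q'.\tag{21}$$

To see this, fill space with copies of the cube, separated by gaps of width $r$. Translate the array by a uniformly random vector of multiples of $r$. Let $K$ be the union of the cubes within distance $\ell$ of $V$, and $\omega$ its Gibbs state with boundary direction $\mathbf n_q$.

Order the cells lexicographically, and put $\varphi_x=\omega(h_x)-T\mathcal S(x\,|\,\text{earlier cells})$. Then $\sum_x\varphi_x=F^q(K)$. By strong subadditivity [20], the entropy of any set is at least the sum of these conditional entropies over its cells. Averaged over translations, the mean of $\varphi_x$ on any box near $V$ equals

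$$\bar\varphi=F^q(\text{cube})/(L+r)^3=O(S).$$

This number is independent of $q$, because the symmetries preserve the cube.

Let $V^+$ be $V$ together with the boxes that touch it. Apply (20) to $\omega$ with $W=V^c$ and with $W=V^+$, letting $\chi$ rise linearly over the width $w=\lambda^{-6}\ell_0$. Since the cube is ordered, each mean cost is at most

$$C\lambda w\mathcal A\,(S+S^2\lambda^{-12}/w^2)\le C\lambda^{-5}S\ell_0\mathcal A .$$

Up to errors of this size,

$$F^q(V\cap K)\le\sum_{x\in V}\varphi_x,\qquad F^q(K\setminus V^+)\le\sum_{x\notin V^+}\varphi_x .$$

By (13), the two left sides add up to at least $F^q(K)-CSr\mathcal A$. The mean of $F^q(V\cap K)$ is therefore $\bar\varphi|V|$, to the accuracy of (21).

Finally we compare $V\cap K$ with $V$. By (13), $F^q(V)$ exceeds the mean of $F^q(V\cap K)$ by at most $CSr|V|/L$. For the reverse inequality, cut the Gibbs state of $V$ along the gaps, with the same width $w$. A given cell lies in the cutting layer with probability at most $Cw/L$. Since $V$ is ordered, the mean cost is at most $C\lambda^{-5}S\ell_0|V|/L$. As $|V|/L\le\mathcal A$, this proves (21).

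The fifth estimate converts free energy barriers into probabilities, in the spirit of exponential localization [11,21]. Let $\rho$ be the Gibbs state on $\Lambda$. For a set of sites $A$, unit vectors $\mathbf v_i$ and $1\le t\le S$, put $D=\sum_{i\in A}(1-\mathbf v_i\cdot\mathbf S_i/S)$. There is a constant $C_0$ with the following property. If every state with $\sigma(D)\le D_0$ has $\mathcal F(\sigma)-\mathcal F(\rho)>C_0(t^2+Tt)|A|$, then

$${\rm Prob}_\rho\big(\mathbf v_i\cdot\Omega_i\ge1-1/t\ \text{ for all }i\in A\big)\le e^{4|A|-tD_0}.\tag{22}$$

In the eigenstate with $S-\mathbf v\cdot\mathbf S=N$, the variable $(1-\mathbf v\cdot\Omega)/2$ is distributed as the $(N+1)$th smallest of $2S+1$ uniform variables. Chernoff's inequality bounds the probability that $\mathbf v\cdot\Omega\ge1-1/t$ by $e^{4-tN/S}$. It is thus enough to show that $\rho(e^{-tD})\le e^{-tD_0}$.

For $0\le t'\le t$, perform the measurement with operators $K_1=\frac12e^{-t'D/2}$ and $K_2=(1-K_1^2)^{1/2}$. It gives states $\sigma_{1,2}$ with probabilities $p_{1,2}$, and $p_1\ge\frac14e^{-2t|A|}$. Each term of $H$ changes $D$ by at most $2/S$, so both double commutators in (18), with $H$ in place of $H'$, are bounded by $Ct^2|A|K_1^2$. The mean energy therefore rises by at most $Ct^2|A|p_1$.

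The measurement is a unital channel, so the mean entropy falls by at most the entropy of the outcome, which is at most $p_1\ln(e/p_1)$. Since $\mathcal F(\sigma_2)\ge\mathcal F(\rho)$, we obtain

$$\mathcal F(\sigma_1)-\mathcal F(\rho)\le C_0(t^2+Tt)|A| .$$

Hence $-d\ln p_1/dt'=\sigma_1(D)>D_0$, and integration proves (22).

We can now define contours. For a tile $\tau$, let $B_\tau$ be the cube of $27$ tiles centered on it. Put $d_\tau=d_{B_\tau}(\Omega)$, and let $q_\tau$ be a minimizing label. If neighboring tiles have different labels, their cubes overlap, so one of them has $d_\tau\ge c$.

For a block $b$, let $b^+$ be the cube of $27$ blocks centered on it. Call $b$ *good with label* $q'$ if the average of $d_\tau+\mathbf 1_{q_\tau\ne q'}$ over the tiles of $b^+$ is at most $\delta=\lambda^{-6}$. A block that is good with no label is *bad*. Adjacent good blocks have the same label. A good block that lies outside $\Lambda$, or is adjacent to a block outside $\Lambda$, has the boundary label $q$.

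Every bad block satisfies

$$\sum_{\tau\subset b^+}d_\tau^4\ge c\,\delta^{2/3}M^2.\tag{23}$$

If the average of $d_\tau$ exceeds $\delta/2$, this follows from $M=\delta^{-4}$. Otherwise every label is absent from more than a fraction $\delta/2$ of the tiles. The isoperimetric inequality in a cube then gives at least $c\delta^{2/3}M^2$ neighboring pairs with different labels.

A *contour* $\Gamma$ is a connected component of the bad blocks. Let it contain $n_\Gamma$ blocks, and let $A_j$ be the components of its complement. We use the standard fact that the blocks of $A_j$ adjacent to $\Gamma$ form a connected set [13,22]. They are good, and so share a label $q_j$. Call $\Gamma$ *outer* if the infinite component has the boundary label $q$. Any block that is not good with label $q$ belongs to an outer contour or is enclosed by one.

We prove that every admissible $\Lambda$ is ordered, by induction on the side of the smallest cube of blocks containing it. Let $\Gamma$ be an outer contour, and suppose that $q_j\ne q$. Then $A_j$ and all blocks adjacent to it lie in $\Lambda$. Otherwise, as $\Lambda^c$ is connected and infinite, some block of $A_j$ adjacent to $\Gamma$ would be in $\Lambda^c$ or adjacent to it, and would have label $q$. So $A_j$ is admissible and fits in a smaller cube, and (21) applies to it by induction. For a single block $\Lambda$ there is no such $A_j$, which starts the induction.

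Let $A$ be the sites of $\Lambda$ within distance $3\ell$ of $\Gamma$, so that $|A|\le C\ell^3n_\Gamma$. Put $t=\lambda^{31}$ and $\zeta=\lambda^{-30}$, and cover the sphere with at most $Ct$ caps $\mathbf v\cdot\Omega\ge1-1/t$. Consider an assignment of caps $\mathbf v_i$ to the sites of $A$ that is realized by some configuration $\Omega^*$ with outer contour $\Gamma$. From here on $d_\tau$, $q_\tau$ and $q_j$ refer to $\Omega^*$. We must show that any state with $\sigma(D)\le\zeta\ell^3n_\Gamma$ has a large free energy.

Let $\zeta_\tau^2$ be the average of $\mathbb E|\Omega_i-\Omega_i^*|^2$ on $B_\tau$ in the state $\sigma$. By (14), the sum of $\zeta_\tau^2$ over the tiles within distance $2\ell$ of $\Gamma$ is at most $C\zeta M^3n_\Gamma$. By (19) and the triangle inequality,

$$d_\tau^4\le C\,{\rm avg}_{B_\tau}\xi+C\zeta_\tau^2 .$$

Let $R_s$ be the set of cells within distance $s$ of $\Gamma$, and put $\Xi(s)=\sum_{x\in R_s}\xi_x$. Since $\zeta M\ll\delta^{2/3}$, summing (23) over the contour gives

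$$\Xi(s)\ge c\lambda^{-4}\mathcal V\quad\text{for }s\ge5\ell/4,\qquad\mathcal V=\ell_0\ell^2n_\Gamma .\tag{24}$$

We now remove the contour, taking for $s$ a multiple of $r$ in $[5\ell/4,3\ell/2]$. There are three steps.

1. Use (16) to bound $F^q(\Lambda)$ by $\sum_jF^q(A_j\cap\Lambda)$ plus the contribution of the boxes of $\Gamma\cap\Lambda$.
2. Use (21) to change the boundary label of each $A_j$ from $q$ to $q_j$. The total surface area involved is at most $6\ell^2n_\Gamma$.
3. Use (16) to remove the remaining boxes of $R_s$, and apply (20) to $\sigma$ with $W=R_s\cup A_j^c$ and $\mathbf n=\mathbf n_{q_j}$.

By subadditivity and the triangle inequality for entropy, the entropies of the pieces add up to at least $\mathcal S(\sigma)-C\lambda|R_s|$. Since $\alpha|R_s|\le C\alpha M\mathcal V$, the result is

$$\mathcal F(\sigma)-F^q(\Lambda)\ge S\,\Xi(s)-C\lambda^{-5}S\mathcal V-\text{cost}.\tag{25}$$

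The width of the cut must be adapted to the local order. For a tile $\tau\subset A_j$ at distance between $\ell$ and $2\ell$ from $\Gamma$, let $D_\tau^2$ be the average of $\mathbb E|\Omega_i-\mathbf n_{q_j}|^2$ on $B_\tau$. Then $D_\tau\le d_\tau+2\cdot\mathbf 1_{q_\tau\ne q_j}+\zeta_\tau$. Each such tile lies in $b^+$ for a good block $b\subset A_j$ adjacent to $\Gamma$. Therefore

$$\sum_\tau(\delta+D_\tau)\le C\delta M^3n_\Gamma .$$

Put $w_\tau=\ell_0(\delta+D_\tau)/10$. Outside $W$, take $\chi(x)$ to be the minimum of $1$ and of $({\rm dist}(x,R_s\cap\tau)-1)_+/w_\tau$ over these tiles. The box average of $\sigma(h_x)$ is at most $S(\varepsilon_0+\xi_x)$, so

$$\text{cost}\le C\lambda S\,[\Xi(s+\ell_0)-\Xi(s)]+C\lambda\sum_\tau\sum_x\big[S+S^2w_\tau^{-2}\,\mathbb E|\Omega_x-\mathbf n_{q_j}|^2\big].\tag{26}$$

The inner sum runs over $x\in B_\tau$ with $s<{\rm dist}(x,\Gamma)\le s+2w_\tau$.

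Choose $s$ uniformly at random. A given cell enters the inner sum with probability at most $Cw_\tau/\ell$. The mean of the second term in (26) is thus at most

$$C\lambda S\ell_0^3M^{-1}\sum_\tau(\delta+D_\tau)\le C\lambda^{-5}S\mathcal V .$$

For the first term, note that $\sigma(h_x)\le CS^2$ and (24) give $\Xi(2\ell)\le S^2\,\Xi(5\ell/4)$. By telescoping, the mean of $\ln[\Xi(s+\ell_0)/\Xi(s)]$ is at most $C\lambda/M$.

By Markov's inequality, some $s$ obeys both bounds up to a factor of $3$. For that $s$, the first term of (26) is at most $C\lambda^2M^{-1}S\,\Xi(s)\le S\,\Xi(s)/2$. Equations (24) and (25) now give

$$\mathcal F(\sigma)-F^q(\Lambda)\ge c\lambda^{-4}S\mathcal V=c\lambda^{-28}S\ell^3n_\Gamma .\tag{27}$$

This exceeds $C_0(t^2+Tt)|A|$, so (22) applies with $D_0=\zeta\ell^3n_\Gamma$. There are at most $(Ct)^{|A|}$ assignments of caps, and $t\zeta=\lambda\gg\ln t$. We obtain the Peierls bound

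$${\rm Prob}(\Gamma\text{ is an outer contour})\le e^{-\ell^3n_\Gamma}.\tag{28}$$

At most $C^n$ contours of $n$ blocks contain or enclose a given block. Each block $b$ is therefore good with label $q$, except with probability at most $e^{-\ell^3/2}$. When it is, the minimum defining $d_b$ is attained at $q$. The Gibbs state has ${\rm avg}_\Lambda\xi\le C\alpha$, so (19) yields

$${\rm avg}_\Lambda\,\mathbb E|\Omega_i-\mathbf n_q|^2\le CM\alpha^{1/2}+4e^{-\ell^3/2}\le\lambda^{-12}.$$

Thus $\Lambda$ is ordered, and the induction is complete.

Average the Gibbs states of growing cubes over translations, and take a limit point. This is a translation invariant KMS state [23], and it satisfies (6) by (14). The bound is uniform in $T$, and limit points of KMS states as $T\to0$ are ground states [23]. This proves (II).

Two further conclusions follow. By (14), $\langle\mathbf S_i\cdot\mathbf S_j\rangle_q\ge S^2[1-C(\ln S)^{-12}]$ in the local frames at every separation. Also, every translation invariant equilibrium state minimizes the free energy density [23], so (15) and (16) give $\mathbb Eu(\Omega_i)\le C\alpha$ in all such states. For $\eta>0$ this excludes $\psi_3$ order.

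We now return to the material. The neutron scattering fit of Savary *et al.* [5] gives, in units of $10^{-2}$ meV,

$$J_\pm=6.5,\qquad J_{\pm\pm}=4.2,\qquad J_{zz}=-2.5,\qquad J_{z\pm}=-0.88 .$$

These correspond to $\eta=0.646$, $\Delta=0.192$ and $\kappa^2=0.0183$, while $\eta/32=0.0202$. All the conditions (4) hold, so the model with these ratios has $\psi_2$ long range order at large $S$. The experimental error bars extend beyond (4), but (II) applies wherever in the $\Gamma_5$ phase the harmonic inequality (5) holds. Reversing the sign of $J_{\pm\pm}$ gives $\psi_3$ order instead.

The result has two main limitations. First, $S_0$ is very large and we have not estimated it, whereas the erbium doublet has effective spin $1/2$. Corrections to the harmonic selection energy are substantial at that value [7], and virtual crystal field excitations provide a second source of selection [24]. Our argument does not decide their relative weight in the real compound. Second, the isotropic exchange model of Ref. [2] has $\eta=2$ and $\Delta=\kappa=0$, on the boundary of (3). Its chain degeneracy makes the harmonic spin reduction diverge [4], and its quantum order remains open.

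In conclusion, the mechanism proposed in Ref. [2] operates in the exact quantum Hamiltonian at large spin, for the exchange ratios measured in Er$_2$Ti$_2$O$_7$. Zero point motion selects the six $\psi_2$ states from a classically degenerate circle and gives the walls between them enough tension to sustain long range order at zero and low temperature.

---

[1] J. Villain, R. Bidaux, J.-P. Carton, and R. Conte, J. Physique **41**, 1263 (1980); E. F. Shender, Sov. Phys. JETP **56**, 178 (1982).

[2] J. D. M. Champion *et al.*, Phys. Rev. B **68**, 020401(R) (2003).

[3] P. Stasiak, P. A. McClarty, and M. J. P. Gingras, arXiv:1108.6053.

[4] M. E. Zhitomirsky, M. V. Gvozdikova, P. C. W. Holdsworth, and R. Moessner, Phys. Rev. Lett. **109**, 077204 (2012).

[5] L. Savary, K. A. Ross, B. D. Gaulin, J. P. C. Ruff, and L. Balents, Phys. Rev. Lett. **109**, 167201 (2012).

[6] A. W. C. Wong, Z. Hao, and M. J. P. Gingras, Phys. Rev. B **88**, 144402 (2013).

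[7] V. S. Maryasin and M. E. Zhitomirsky, Phys. Rev. B **90**, 094412 (2014).

[8] J. Oitmaa *et al.*, Phys. Rev. B **88**, 220404(R) (2013).

[9] M. Biskup, L. Chayes, and S. A. Kivelson, Ann. Henri Poincaré **5**, 1181 (2004).

[10] M. Biskup, L. Chayes, and S. Starr, Commun. Math. Phys. **269**, 611 (2007).

[11] C. Yin and A. Lucas, arXiv:2603.13212.

[12] H. Yan, O. Benton, L. Jaubert, and N. Shannon, Phys. Rev. B **95**, 094422 (2017).

[13] S. A. Pirogov and Ya. G. Sinai, Theor. Math. Phys. **25**, 1185 (1975); S. Friedli and Y. Velenik, *Statistical Mechanics of Lattice Systems* (Cambridge University Press, 2017), Chap. 7.

[14] E. Presutti, *Scaling Limits in Statistical Mechanics and Microstructures in Continuum Mechanics* (Springer, 2009); N. Crawford, arXiv:1208.3149.

[15] E. H. Lieb, Commun. Math. Phys. **31**, 327 (1973).

[16] M. Correggi and A. Giuliani, J. Stat. Phys. **149**, 234 (2012).

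[17] C. L. Henley, Phys. Rev. Lett. **96**, 047201 (2006).

[18] L. Modica and S. Mortola, Boll. Un. Mat. Ital. B **14**, 285 (1977).

[19] R. Hardt, D. Kinderlehrer, and F.-H. Lin, Commun. Math. Phys. **105**, 547 (1986).

[20] E. H. Lieb and M. B. Ruskai, J. Math. Phys. **14**, 1938 (1973).

[21] J. Fröhlich and E. H. Lieb, Commun. Math. Phys. **60**, 233 (1978). The integration over $t'$ is Herbst's argument from the theory of concentration of measure.

[22] Á. Timár, Proc. Amer. Math. Soc. **141**, 475 (2013).

[23] O. Bratteli and D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2* (Springer, 1997), Secs. 5.3 and 6.2.

[24] J. G. Rau, S. Petit, and M. J. P. Gingras, Phys. Rev. B **93**, 184408 (2016).
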